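\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Cp}{\mathbf C_p}
\newcommand{\A}{\mathbf A}
\newcommand{\TT}{\mathbf T}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathrm H}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\mathrm{la}}
\newcommand{\rig}{\mathrm{rig}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
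\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Sen}{Sen}
\DeclareMathOperator{\Capl}{Cap}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\newcommand{\tCap}{\widetilde{\mathrm{Cap}}}

\title{A short proof of the infinitesimal character formula\\ for the completed cohomology of $\GL_n$ over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a CM field containing an imaginary quadratic field. For $p$ split in that field, Ivan\v{c}i\'c and McDonald proved that Hodge--Tate--Sen weights govern the infinitesimal action on the $p$-adic completed cohomology of $\GL_n/F$ at a non-Eisenstein decomposed generic maximal ideal. We give a simpler proof, based on the cohomology of $U(n,n)$ with coefficients in an Iwasawa algebra. It works for every prime $p$.
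\end{abstract}

\tableofcontents

\section{Introduction}

Fix a prime $p$, a finite extension $L/\Q_p$ and a CM field $F$, and put $G=\Res_{F/\Q}\GL_n$. Emerton's completed cohomology groups $\wt\HH^i(K^p,L)$ \cite{Eme06} are admissible Banach representations of $G(\Q_p)$. Two commutative algebras act on their locally analytic vectors: a big Hecke algebra $\TT^S(K^p)$, and the centre $Z(\mf g)$ of the enveloping algebra. Dospinescu, Pa\v{s}k\={u}nas and Schraen predict that the first action determines the second \cite[Conjecture 9.34]{DPS25}. To a family $\rho$ of Galois representations they attach a character $\zeta^C_\rho$ of $Z(\mf g)$, which records its Hodge--Tate--Sen weights, and this should be the infinitesimal character when $\rho$ corresponds to the Hecke action.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro}
Assume that $F$ contains an imaginary quadratic field. Let $\mf m\subset\TT^S(K^p)$ be a non-Eisenstein decomposed generic maximal ideal, and let $\rho$ be the associated Galois representation with coefficients in the localized Hecke algebra. Then $Z(\mf g)$ acts on $\wt\HH^i(K^p,L)_{\mf m}^{\la}$ through $\zeta^C_\rho$ for every $i\ge0$.
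\end{theorem}

When $p$ splits in the imaginary quadratic field, or more generally when the $p$-adic places of $F^+$ split in $F$, this is the main theorem of Ivan\v{c}i\'c and McDonald \cite{IM26}. The earlier cases of the conjecture, in \cite{DPS25,PQ25}, rest on a density of classical vectors that is not available for $G$. Our purpose is to simplify the proof in \cite{IM26}. We use no result of that paper, and in particular we construct $\rho$.

\subsection{On the method of proof}

The outer frame is that of \cite{IM26}, which builds on \cite{HLTT16,Sch15,ACC23}. One views $G$ as the Siegel Levi subgroup of a unitary group $\wt G$, applies the vanishing theorem of Caraiani--Scholze and Koshikawa, proves the result for $\wt G$, and descends to $G$ through the boundary, using cyclotomic twists to separate $\rho$ from its conjugate dual. As in \cite{DPS25}, the link with classical forms is the density of polynomials among locally analytic functions.

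The main simplification comes from working at one finite level $\wt K$ and taking the Iwasawa algebra $\Lambda$ of $\wt K_p$ as coefficient module. Let $d$ be the complex dimension of the locally symmetric space of $\wt G$. The Siegel boundary is fibred in tori of real dimension exactly $d$, and by a Koszul computation these have no cohomology with coefficients in $\Lambda$ below degree $d$. It follows at once that the localized compactly supported cochain complex is a \emph{free resolution of a single module} $M$, and that $M$ embeds in a product of spaces of cusp forms. An identity of operators that holds on cusp forms therefore holds on $M$. It then holds up to homotopy on the resolution, and so on compactly supported completed cohomology in all degrees.

\begin{remark}
The module $M$ is the Poincar\'e dual description of the torsion-free completed homology group in \cite{IM26}, although we never need this. The following ingredients of \cite{IM26} disappear.
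\begin{enumerate}[label=(\arabic*)]
\item The Poincar\'e duality spectral sequence, and with it the dual maximal ideal and the comparisons of $C$-group characters under involutions.
\item The vanishing and surjectivity theorems at infinite level from \cite{CS24,HJ23}, and the determinants over derived Hecke algebras from \cite{CGH20}. Proposition \ref{prop:res} and Corollary \ref{cor:det} take their place.
\item Supercuspidal types, Emerton's spectral sequence and Franke's theorem. The classes we meet are interior, so regularity of the weight makes them cuspidal. This is why $p$ need not split.
\item The infinitesimal characters of pseudocharacters from \cite{PQ25}, which depend on the normality of local pseudodeformation rings. We take traces of Sen's operator in a Cayley--Hamilton algebra (Lemma \ref{lem:sen}).
\item The generation of $Z(\mf g)$ by twisted Harish-Chandra images. We compare leading coefficients in one polynomial identity.
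\end{enumerate}
\end{remark}

\subsection{Overview of sections}

Section \ref{sec:setup} sets up the objects and states the results we quote. Section \ref{sec:unitary} treats the unitary group, and Section \ref{sec:levi} passes to its Levi subgroup. In Section \ref{sec:twist} we vary a twisting character, first to construct $\rho$ and then to finish the proof.

\subsection{Notation and conventions}

Let $F^+\subset F$ be the maximal totally real subfield and $c$ complex conjugation. Let $\OO$ and $k$ be the ring of integers and the residue field of $L$. Theorem \ref{thm:intro} can be checked after extending scalars, one maximal ideal at a time. We therefore enlarge $L$ freely. In particular it receives all embeddings $\tau$ of $F$, and $\mf m$ has residue field $k$. Lie algebras are taken over $L$.

We write $\Gal_{F,N}$ for the Galois group of the maximal extension of $F$ unramified outside an integer $N$. Frobenius elements are geometric and correspond to uniformizers under $\Art_F$. The cyclotomic character $\eps$ has Hodge--Tate weight $1$. For an $n$-dimensional representation $r$ put $r^\dagger=r^{c,\vee}\eps^{1-2n}$. Determinants are those of \cite{Che14}. If $f$ is a monic polynomial of degree $n$ and $u$ is a unit, put $f^{[u]}(X)=u^nf(X/u)$.

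A \emph{coefficient ring} is a complete Noetherian local $\OO$-algebra $R$ with finite residue field. The functions on its generic fibre form the Fr\'echet algebra $R^{\rig}=\varprojlim_jR_j$, where $R_j=R[\mf m_R^j/p]^\wedge[1/p]$. The image of $R[1/p]$ in $R^{\rig}$ is dense.

\section{Setup}\label{sec:setup}

\subsection{The Hecke algebra}

Let $K^p\subset G(\A^{p,\infty})$ be compact open. Let $S$ be a finite set of places of $F$, containing those above $p$, outside which $K^p$ is $\prod_v\GL_n(\OO_{F_v})$. For $v\notin S$, the standard Hecke operators $T_{v,j}$ define
\[
P_v(X)=\sum_{j=0}^n(-1)^jq_v^{j(j-1)/2}T_{v,j}X^{n-j}.
\]
The profinite ring $\TT^S(K^p)$ is the closure of the spherical Hecke algebra outside $S$ acting on all the groups $\HH^i(X_{K^pK_p},\OO/p^m)$. Our locally symmetric spaces are those of \cite[\S2.1]{ACC23}, so $X_{K^pK_p}$ has dimension $d-1$, where $d=n^2[F^+:\Q]$. For a maximal ideal $\mf m$ put
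\[
\Pi^i=\wt\HH^i(K^p,L)_{\mf m},\qquad
\TT=\text{the image of $\TT^S(K^p)_{\mf m}$ in }\textstyle\prod_i\End(\Pi^i).
\]
Then $\Pi^i=0$ for $i\ge d$, and we may assume that some $\Pi^i$ is nonzero. The ring $\TT$ is local and profinite, and its topology is that of pointwise convergence.

Fix an integer $N_0$ divisible by $p^2$, by the primes ramified in $F$ and by the primes below $S$, such that $K^p$ contains the prime-to-$p$ part of the principal congruence subgroup of level $N_0$. By \cite{Sch15} there is a semisimple $\ol\rho:\Gal_{F,N_0}\to\GL_n(k)$ with Frobenius characteristic polynomials $P_v \bmod\mf m$. Those of $\ol\rho^\dagger$ are $Q_v\bmod\mf m$, where $Q_v$ is the monic polynomial whose roots are $q_v^{2n-1}$ divided by the roots of $P_{v^c}$.

Let $\ell\ne p$ split completely in $F$. A mod $p$ representation is \emph{generic at $\ell$} if at each $v\mid\ell$ it is unramified and its Frobenius eigenvalues satisfy $\alpha_i/\alpha_j\ne\ell$ for $i\ne j$. We assume that $\mf m$ is \emph{non-Eisenstein}, meaning that $\ol\rho$ is absolutely irreducible, and \emph{decomposed generic}, meaning that $\ol\rho$ is generic at some $\ell$. By Chebotarev we may fix such an $\ell$ not dividing $N_0$.

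\subsection{Locally analytic vectors and Sen polynomials}

Let $K_0$ be a uniform pro-$p$ group, $\Lambda=\OO[[K_0]]$, and $\DD$ the algebra of $L$-valued locally analytic distributions on $K_0$. The ring $\Lambda$ is local and Noetherian. We use the following facts from \cite{ST02,ST03}. The Fr\'echet topology of $\DD$ is defined by multiplicative norms, each at most $1$ on $\Lambda$ and bounded on $\mf m_\Lambda$ by a constant less than $1$. In particular $\DD$ is a domain. It is flat over $\Lambda$. For a finitely generated $\Lambda$-module $M$, the space $M_\DD=\DD\otimes_\Lambda M$ is Fr\'echet. Morphisms of admissible Banach representations have closed image, the functor $\Pi\mapsto\Pi^{\la}$ is exact on them, and $\Pi^{\la}$ is dual to $\DD\otimes_\Lambda\Pi'$.

The next lemma is well known; compare \cite[\S3.1]{BHS17} and \cite{Pan20}.

\begin{lemma}\label{lem:rig}
Let a coefficient ring $R$ act $\Lambda$-linearly on a finitely generated $\Lambda$-module $M$, or on an admissible Banach representation $\Pi$ preserving an open bounded lattice. Then the action on $M_\DD$, respectively $\Pi^{\la}$, extends uniquely to an action of $R^{\rig}$ with continuous orbit maps $t\mapsto tx$.
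\end{lemma}

\begin{proof}
As $M/\mf m_\Lambda M$ is finite, $\mf m_R^bM\subset\mf m_\Lambda M$ for some $b$, and so $\mf m_R^{bj}M\subset\mf m_\Lambda^jM$. Fix generators of $M$ and one of the norms on $\DD$. For large $j$, the ring $R[\mf m_R^j/p]$ then acts with norm at most $1$ for the quotient seminorm on $M_\DD$. Thus $R_j$ acts on the completion. Pass to the limit over the norms, and dualize to treat $\Pi^{\la}$. Uniqueness follows from the density of $R[1/p]$.
\end{proof}

By the same density, continuous $R$-linear maps between such spaces are $R^{\rig}$-linear.

Let $\tau:F\to L$ induce the place $v\mid p$. For a $\Q_p$-Banach algebra $B$, not necessarily commutative, Sen attaches to each continuous homomorphism $\Gal_{F_v}\to B^\times$ an element $\Theta\in B\widehat\otimes_{\Q_p}\Cp$, compatibly with continuous maps of Banach algebras (\cite{Sen88,Sen93}; it is used in this form in \cite{BC09}). If $B=M_m(A)$ with $A$ affinoid over $L$, the characteristic polynomial of $\Theta$ has coefficients in $A\otimes_{\Q_p}F_v$, and applying $\tau$ gives a polynomial over $A$. In this way a representation $r$ over a coefficient ring $R$ has a Sen polynomial $\Sen_\tau(r)\in R^{\rig}[X]$.

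\begin{lemma}\label{lem:sen}
To each continuous $m$-dimensional determinant $D$ of $\Gal_{F,N}$ over a coefficient ring $R$ one can attach a monic polynomial $\Sen_\tau(D)\in R^{\rig}[X]$ of degree $m$, compatibly with change of $R$, so that $\Sen_\tau(D)=\Sen_\tau(r)$ whenever $D$ comes from a continuous representation $r$.
\end{lemma}

\begin{proof}
Let $E$ be the Cayley--Hamilton quotient of $R[[\Gal_{F,N}]]$ for $D$. By \cite[Proposition 3.6]{WE18} it is a finite $R$-module, and $\Gal_{F,N}\to E^\times$ is $\mf m_R$-adically continuous. So $E\otimes_RR_j$ is a Banach algebra with a Sen element $\Theta_j$, and $D$ gives it an $R_j$-linear trace. Extend $\tau:F_v\to L$ to a continuous $F_v$-linear map $\tau':\Cp\to L$, once and for all. For $1\le b\le m$ the elements $(\tr\otimes\tau')(\Theta_j^b)\in R_j$ are compatible as $j$ varies. Define $\Sen_\tau(D)$ to be the monic polynomial having them as power sums. This is functorial in $R$. If $D$ comes from $r$, then $r$ induces a trace-preserving map $E\to M_m(R)$, which carries $\Theta_j$ to the Sen element of $r$.
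\end{proof}

On the automorphic side we have $\mf g=\prod_\tau\mf{gl}_n$. Let $\Capl_\tau\in Z(\mf g)[X]$ be the Capelli polynomial of the factor $\tau$, normalized to act on the irreducible representation of highest weight $\lambda$ by
\begin{equation}\label{eq:cap}
\prod_j\bigl(X-(\lambda_{\tau,j}+1-j)\bigr).
\end{equation}
By Harish-Chandra's isomorphism, the non-leading coefficients of the $\Capl_\tau$ freely generate $Z(\mf g)$. For an $n$-dimensional $\rho$ over $R$, the character $\zeta_\rho^C:Z(\mf g)\to R^{\rig}$ is given by
\begin{equation}\label{eq:zeta}
\zeta_\rho^C(\Capl_\tau)=\Sen_\tau(\rho)\qquad\text{for all }\tau.
\end{equation}
Indeed, the recipe of \cite[\S4.7]{DPS25}, with twisting element $(1,t^{-1},\dots,t^{1-n})$, takes as Harish-Chandra parameter the Sen operator plus $(n-1)/2$. The Harish-Chandra parameter of $\lambda$ consists of the roots of \eqref{eq:cap} plus the same constant.

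\subsection{The unitary group}

Let $\Psi$ be the $n\times n$ antidiagonal matrix of ones. Let $\wt G\subset\Res_{F/\Q}\GL_{2n}$ be the unitary group of $\left(\begin{smallmatrix}0&\Psi\\-\Psi&0\end{smallmatrix}\right)$, and $P=G\ltimes U$ its block upper triangular parabolic. Here $G$ is embedded by $g\mapsto\operatorname{diag}(\Psi\,{}^t(g^c)^{-1}\Psi,\,g)$, and $U$ is a vector group of dimension $d$ over $\Q$. Each $\tau:F\to L$ identifies a factor of $\wt{\mf g}$ with $\mf{gl}_{2n}$. Formula \eqref{eq:cap}, with $1\le j\le 2n$, then defines $\tCap_\tau\in Z(\wt{\mf g})[X]$. A dominant weight $\lambda$ of $\wt G$ is \emph{regular} if $\lambda_{\tau,1}>\dots>\lambda_{\tau,2n}$ for all $\tau$. Let $V_\lambda$ be the irreducible representation of highest weight $\lambda$, and $W_\lambda$ its dual.

Consider characters $\chi=\psi\eps^a$ of $\Gal_\Q$, where $a\in\Z$ and $\psi$ is a Dirichlet character unramified at $\ell$. Call $\chi$ \emph{generic} if $\ol\rho\,\ol\chi\oplus\ol\rho^\dagger\ol\chi^{-1}$ is generic at $\ell$. The trivial character need not be generic, but Lemma \ref{lem:char} supplies many that are. \emph{Fix a generic $\chi$ until the end of Section \ref{sec:levi}.}

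Let $N$ be $N_0$ times the conductor of $\psi$. Let $\wt K\subset\wt G(\A^\infty)$ and $K_N\subset G(\A^\infty)$ be the principal congruence subgroups of level $N$. They are neat, and $\wt K_p$ is uniform. Write $\wt X$ for the locally symmetric space of level $\wt K$, $\partial\wt X$ for its Borel--Serre boundary, and
\[
\wt X^P=P(\Q)\backslash\bigl(X^P\times\wt G(\A^\infty)\bigr)/\wt K\ \subset\ \partial\wt X
\]
for the Siegel stratum, where $X^P$ is the product of $U(\R)$ and the symmetric space of $G$.

The character $f_\chi=\chi\circ\Art_F\circ\det$ of $G(\A^\infty)$ is trivial on $G(\Q)$ and on $K_N^p$, and it equals $\Nm_{F/\Q}(\det)^a$ on $K_{N,p}$. Multiplication by it is an automorphism of $\wt\HH^i(K_N^p,L)$, with
\begin{equation}\label{eq:twist}
T_{v,j}(f_\chi x)=\chi(\Frob_v)^jf_\chi\,T_{v,j}x,\qquad g(f_\chi x)=f_\chi(g)f_\chi\,gx\quad(g\in K_{N,p}).
\end{equation}

Let $\wt\TT$ be the abstract spherical Hecke algebra of $\wt G$ over $\OO$ away from $N$. For $v\nmid N$ there is a Hecke polynomial $\wt P_v\in\wt\TT[X]$ of degree $2n$, and the unnormalized Satake map $\mc S$ to the Hecke algebra of $G$ sends it to $P_vQ_v$ \cite[Proposition--Definitions 5.2, 5.3]{NT16}. Let $\mc S_\chi:\wt\TT\to\TT$ be $\mc S$ followed by $T_{v,j}\mapsto\chi(\Frob_v)^jT_{v,j}$. Then
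\begin{equation}\label{eq:satake}
\mc S_\chi(\wt P_v)=P_v^{[\chi(\Frob_v)]}\,Q_v^{[\chi(\Frob_v)^{-1}]}.
\end{equation}
Put $\wt{\mf m}=\mc S_\chi^{-1}(\mf m)$. By \eqref{eq:twist}, this is the pullback under $\mc S$ of a non-Eisenstein maximal ideal occurring at level $K_N$, with residual representation $\ol\rho\,\ol\chi$. We quote three results about $\wt X$.

\begin{theorem}\label{thm:inputs}
\begin{enumerate}[label=(\arabic*)]
\item $\HH^i(\wt X,k)_{\wt{\mf m}}=0$ for $i<d$, and $\HH^i_c(\wt X,k)_{\wt{\mf m}}=0$ for $i>d$.
\item Restriction $\HH^*(\partial\wt X,k)_{\wt{\mf m}}\to\HH^*(\wt X^P,k)_{\wt{\mf m}}$ is an isomorphism.
\item Let $\lambda$ be regular. The image of $\HH^d_c(\wt X,W_\lambda)\to\HH^d(\wt X,W_\lambda)$ has a basis of $\wt\TT$-eigenvectors over $\ol\Q_p$. For each eigensystem $x$ there is a continuous $r_x:\Gal_{F,N}\to\GL_{2n}(\ol\Q_p)$ with Frobenius characteristic polynomials $x(\wt P_v)$ and $\tau$-Hodge--Tate weights $\lambda_{\tau,j}+1-j$.
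\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) uses that $\chi$ is generic. It is \cite[Theorem 1.1]{CS24}, freed of its auxiliary hypotheses by \cite[Theorem 1.3]{Kos21}. Part (2) is \cite[Theorem 2.4.2]{ACC23}, whose proof shows that the other strata do not contribute. In (3), interior cohomology of regular weight is cuspidal (\cite{LS04}; see \cite[Proposition 8.1]{Jan14}), and \cite[Theorem 2.3.3]{ACC23} gives $r_x$. That reference uses the opposite sign for Hodge--Tate weights, and its weight is to be read as the highest weight of the coefficient system, as noted in \cite{IM26}.
\end{proof}

\subsection{Cohomology with coefficients in Iwasawa modules}\label{sec:complexes}

From now on $\Lambda$ and $\DD$ refer to $K_0=\wt K_p$. A \emph{right} $\Lambda$-module $V$ defines a local system on $\wt X$, whose sections satisfy $s(xh)=s(x)h_p$ for $h\in\wt K$. We regard $W_\lambda$ as a right $\DD$-module by transposition, so $Z(\wt{\mf g})$ acts on $W_\lambda$ and $V_\lambda$ by the same character.

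Consider the cohomology of $\wt X$, its compactly supported cohomology, and the cohomology of $\partial\wt X$ and of $\wt X^P$, labelled by $?=\emptyset,c,\partial,P$. A finite cell structure computes each of them, for all $V$ at once, as the cohomology of $V\otimes_\Lambda(-)$ applied to a bounded complex of finite free left $\Lambda$-modules. The algebra $\wt\TT$ acts on these complexes up to homotopy, and homotopy classes of maps between them form profinite groups.

We localize in the usual way (cf.\ \cite[\S2.1]{GN22}). Choose $t_0\in1+\wt{\mf m}$ lying in the finitely many other maximal ideals that occur for $V=k$. The idempotent $\lim_jt_0^{j!}$ cuts out a summand $C_?$ of each complex. As $\Lambda$ is local, we may take $C_?$ finite free and minimal, meaning that $k\otimes_\Lambda C_?$ has zero differentials. Write
\[
\HH^i_?(V)=\HH^i(V\otimes_\Lambda C_?).
\]
For $V=k$ this is the localization at $\wt{\mf m}$. There is a Hecke-equivariant exact sequence, natural in $V$,
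\begin{equation}\label{eq:les}
\cdots\to\HH^{i-1}_\partial(V)\to\HH^i_c(V)\to\HH^i(V)\to\HH^i_\partial(V)\to\cdots,
\end{equation}
and we let $\HH^i_!(V)$ be the image of $\HH^i_c(V)$ in $\HH^i(V)$. By minimality and Nakayama's lemma, parts (1) and (2) of Theorem \ref{thm:inputs} say that
\begin{equation}\label{eq:degrees}
C^i=0\ \ (i<d),\qquad C_c^i=0\ \ (i>d),\qquad C_\partial\cong C_P.
\end{equation}

Let $\CC$ be the space of continuous functions $\wt K_p\to L$, with right action $(\phi h)(g)=\phi(hg)$. The groups $\HH^i_?(\CC)$ are the localized completed cohomology groups, and the completed cohomology of $G$ has the same description (cf.\ \cite[\S2.1]{Eme06}). They are admissible Banach representations through right translation on $\CC$. The subspace $\CC^{\la}$ is a $\DD$-bimodule. An element $z\in Z(\wt{\mf g})$ is central in $\DD$, so
\begin{equation}\label{eq:central}
z\phi=\phi z\qquad(\phi\in\CC^{\la}).
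\end{equation}

\section{Infinitesimal action for the unitary group}\label{sec:unitary}

\subsection{A free resolution}

\begin{lemma}\label{lem:torus}
Let $\Gamma\cong\Z^d$ be a lattice in $U(\Q)$, mapped into $\wt K_p$ by conjugation by an element of $\wt G(\Q_p)$. Then $\HH^j(\Gamma,\Lambda)=0$ for $j<d$, and $\HH^j(\Gamma,\CC)=0$ for $j>0$.
\end{lemma}

\begin{proof}
Let $\gamma_1,\dots,\gamma_d$ be a basis of $\Gamma$. Its cohomology is that of the Koszul complex on the elements $y_j=\gamma_j-1$. The closure of $\Gamma$ is $\Z_p^d$, with Iwasawa algebra $A=\OO[[y_1,\dots,y_d]]$, and the projections from $\wt K_p$ to its left and right coset spaces have continuous sections. Hence $\Lambda$ is a product of copies of $A$, on which the $y_j$ form a regular sequence. This gives the first claim. Likewise $\CC$ is the space of continuous functions from $\Z_p^d$ to a Banach space, and $y_j$ shifts Mahler coefficients in the $j$-th variable. So $y_j$ is surjective on the common kernel of $y_1,\dots,y_{j-1}$, which gives the second claim.
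\end{proof}

\begin{proposition}\label{prop:res}
The complex $C_c$ is a free resolution of $M=\HH^d_c(\Lambda)$, and the map $M\to\HH^d(\Lambda)\subset C^d$ is injective.
\end{proposition}

\begin{proof}
The components of $\wt X^P$ are classifying spaces of groups $P(\Q)\cap g\wt Kg^{-1}$. Each such group has the normal subgroup $\Gamma=U(\Q)\cap g\wt Kg^{-1}$, to which Lemma \ref{lem:torus} applies. By Hochschild--Serre, $\HH^i(\wt X^P,\Lambda)=0$ for $i<d$. Hence $\HH^i_\partial(\Lambda)=0$ for $i<d$ by \eqref{eq:degrees}. Now \eqref{eq:les} shows that $\HH^i_c(\Lambda)\to\HH^i(\Lambda)$ is injective for $i\le d$. Both assertions follow from \eqref{eq:degrees}.
\end{proof}

By flatness, $\DD\otimes_\Lambda C_c$ resolves $M_\DD=\HH^d_c(\DD)$, and $M\subset M_\DD\subset\DD\otimes_\Lambda C^d$.

\subsection{Cusp forms and a determinant}

A vector $w\in W_\lambda$ gives a map of right modules $\DD\to W_\lambda$, $\mu\mapsto w\mu$. It induces a continuous map
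\[
\pi_w:M_\DD\longrightarrow\HH^d_!(W_\lambda),
\]
which commutes with $\wt\TT$ and with $Z(\wt{\mf g})$.

\begin{proposition}\label{prop:separate}
The maps $\pi_w$, for regular $\lambda$ and $w\in W_\lambda$, are jointly injective.
\end{proposition}

\begin{proof}
We have $M_\DD\subset\DD\otimes_\Lambda C^d$ and $\HH^d(W_\lambda)\subset W_\lambda\otimes_\Lambda C^d$, with $C^d$ free. So it suffices to show that a distribution $\mu$ killing all regular $W_\lambda$ is zero.

Let $z_0\in Z(\wt{\mf g})$ be the product over $\tau$ of the resultants of $\tCap_\tau(X)$ and $\tCap_\tau(X+1)$. By \eqref{eq:cap}, it kills $W_\lambda$ exactly when $\lambda$ is not regular. Thus $z_0\ne0$, and $z_0\mu$ kills every $W_\lambda$. It therefore vanishes on all matrix coefficients, that is, on all algebraic functions on $\wt G$. Now $\wt K_p$ is a closed submanifold of the free $\Z_p$-module $M_{2n}(\OO_F\otimes\Z_p)$, and by Amice's theorem a distribution on such a module is determined by its values on polynomials. Hence $z_0\mu=0$. Since $\DD$ is a domain, $\mu=0$.
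\end{proof}

Let $R$ be the closed $\OO$-subalgebra of the profinite ring $\End_\Lambda(M)$ generated by the coefficients of all the $\wt P_v$. We may assume $M\neq0$, since otherwise $C_c=0$.

\begin{corollary}\label{cor:det}
The ring $R$ is a coefficient ring. It carries a continuous $2n$-dimensional determinant $\wt D$ of $\Gal_{F,N}$ with $\wt D(X-\Frob_v)=\wt P_v$ for $v\nmid N$.
\end{corollary}

\begin{proof}
The ring $R$ acts continuously on $\HH^d_c(W_\lambda)=W_\lambda\otimes_\Lambda M$, and hence on its quotient $\HH^d_!(W_\lambda)$. By Proposition \ref{prop:separate} and Theorem \ref{thm:inputs}(3), the eigensystems $x$ of regular weight embed the compact ring $R$ in a product of $p$-adic fields. The representation $\prod_xr_x$ has Frobenius characteristic polynomials in $R[X]$. By Chebotarev its determinant is defined over $R$ \cite[Example 2.32]{Che14}.

The ideal $\wt{\mf m}$ acts nilpotently on $k\otimes_\Lambda M=\HH^d_c(k)$, so $R$ is local with residue field $k$. The universal deformation ring of the reduction of $\wt D$ is Noetherian \cite[Propositions 3.3, 3.7]{Che14}. Its image in $R$ is compact and dense, so $R$ is Noetherian.
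\end{proof}

\subsection{The action in all degrees}

By Proposition \ref{prop:res}, $\End_\Lambda(M)$ is the compact ring of chain endomorphisms of $C_c$ modulo homotopy. So $R$ acts continuously on every $\HH^i_c(\CC)$, extending the Hecke action and preserving the lattice of integral classes.

\begin{theorem}\label{thm:unitary}
For all $i$ and $\tau$ we have $\tCap_\tau=\Sen_\tau(\wt D)$ as operators on $\HH^i_c(\CC)^{\la}$.
\end{theorem}

\begin{proof}
Let $z\in Z(\wt{\mf g})$ and $s\in R^{\rig}$ be corresponding coefficients of the two polynomials. They agree on $\HH^d_!(W_\lambda)$ for regular $\lambda$, by Theorem \ref{thm:inputs}(3) and Lemma \ref{lem:sen}. By Proposition \ref{prop:separate} they agree on $M_\DD$. Choose $t_j\in R[1/p]$ tending to $s$. Then $t_j-z\to0$ pointwise on $M_\DD$.

Lift $t_j-z$ to a chain endomorphism $u_j$ of the free resolution $\DD\otimes_\Lambda C_c$. We can arrange that the matrix entries of $u_j$ tend to $0$ in $\DD$. Indeed, each differential $\partial$ of the augmented resolution maps a Fr\'echet space onto a closed subspace, the kernel of the next map. By the open mapping theorem, null sequences in that kernel lift to null sequences. So, by descending induction on the degree, we define $u_j(b)$ on each basis vector $b$ to be a null sequence lifting $u_j(\partial b)$.

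Let $y\in\HH^i_c(\CC)^{\la}$. Since passing to locally analytic vectors is exact, $y$ is represented by a cocycle $\phi$ in
\[
\CC^{\la}\otimes_\Lambda C_c=\CC^{\la}\otimes_\DD(\DD\otimes_\Lambda C_c).
\]
Any two lifts of $t_j-z$ are homotopic. One of them is a lift of $t_j$ minus multiplication by $z$. By \eqref{eq:central}, it follows that $u_j\phi$ represents $(t_j-z)y$. But $u_j\phi\to0$, because $\mu\mapsto f\mu$ is continuous on $\DD$ for each $f\in\CC^{\la}$. Hence $zy=\lim_jt_jy=sy$.
\end{proof}

\section{Compatibility with the Levi subgroup}\label{sec:levi}

We have the Iwahori decomposition $\wt K_p=U_0K_{N,p}\ol U_0$, where $U_0$ and $\ol U_0$ are the intersections of $\wt K_p$ with $U(\Q_p)$ and with its opposite. Put $P_0=U_0K_{N,p}$. The next statement is a weak form of \cite[Theorem 5.4.1]{ACC23}. We prove it, so as to make no assumption on $p$.

\begin{proposition}\label{prop:ev}
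There is a continuous linear surjection $\ev:\HH^i_\partial(\CC)\to\Pi^i$, which is also surjective on locally analytic vectors, such that
\[
\ev(ty)=\mc S_\chi(t)\ev(y),\qquad \ev(ugy)=\Nm_{F/\Q}(\det g)^a\,g\ev(y)
\]
for $t\in\wt\TT$, $u\in U_0$ and $g\in K_{N,p}$.
\end{proposition}

\begin{proof}
The image $Y$ of $X^P\times P(\A^\infty)$ is open and closed in $\wt X^P$. It is a bundle over $X_{K_N}$ whose fibres are tori $\Gamma\backslash U(\R)$, with monodromy dense in $U_0$. By Lemma \ref{lem:torus} and the Leray spectral sequence,
\[
\HH^i(Y,\CC)\cong\HH^i(X_{K_N},\CC^{U_0})\cong\Ind_{P_0}^{\wt K_p}\wt\HH^i(K_N^p,L).
\]
Here $\Ind$ is continuous induction. The second isomorphism holds because $\CC^{U_0}$ is induced from the continuous functions on $K_{N,p}$, and $\Ind$ is the exact functor of continuous functions on $\ol U_0$.

Restricting to $Y$ and evaluating at $1$ gives a $P_0$-equivariant map $\HH^i(\wt X^P,\CC)\to\wt\HH^i(K_N^p,L)$. It carries $t$ to $\mc S(t)$: by the Iwasawa decomposition $t$ is a combination of cosets with representatives in $P$, and $\mc S(t)$ is obtained by projecting these to $G$ \cite[\S2.2]{NT16}. A vector $x$ is the value at $1$ of the function $ug\ol u\mapsto gx$, and this function is locally analytic if $x$ is. So the map is surjective, and remains so on locally analytic vectors.

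Now multiply by $f_\chi^{-1}$, take the trace from level $K_N^p$ to level $K^p$, and project to $\Pi^i$. The last two maps are equivariantly split surjections. By \eqref{eq:twist} the composite $\ev$ has the stated equivariance. Finally $\mc S_\chi(t_0)^{j!}\to1$ in $\TT$, so $\ev$ factors through the summand $\HH^i_P(\CC)\cong\HH^i_\partial(\CC)$.
\end{proof}

Put $\Capl^\dagger_\tau(X)=(-1)^n\Capl_{\tau c}(1-2n-X)$, a monic polynomial of degree $n$.

\begin{theorem}\label{thm:levi}
The map $\mc S_\chi$ induces a continuous homomorphism $R\to\TT$. For the resulting action of $R^{\rig}$, we have
\[
\Capl_\tau(X-a)\,\Capl^\dagger_\tau(X+a)=\Sen_\tau(\wt D)(X)\qquad\text{on }\Pi^{i,\la}.
\]
\end{theorem}

\begin{proof}
We may assume $i<d$. By \eqref{eq:les} and \eqref{eq:degrees}, $\HH^i_\partial(\CC)$ embeds in $\HH^{i+1}_c(\CC)$, with closed image by admissibility. This subspace and $\ker(\ev)$ are stable under a dense subring of $R$, hence under $R$. So $R$ acts on the $\Pi^i$, continuously for pointwise convergence. The dense subring acts through $\mc S_\chi$, and $\TT$ is compact, so $R$ acts through $\TT$.

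For $z\in Z(\wt{\mf g})$ let $\HC(z)\in Z(\mf g)$ be its Harish-Chandra projection, characterized by $z-\HC(z)\in\mf u\,U(\wt{\mf g})$, where $\mf u$ is the Lie algebra of $U$. Then $z$ and $\HC(z)$ agree on $V_\lambda/\mf uV_\lambda$. This is the irreducible representation of $G$ containing the lowest weight of $V_\lambda$. Its highest weight is $(\lambda_{\tau,1},\dots,\lambda_{\tau,n})$ at $\tau$ and $(-\lambda_{\tau,2n},\dots,-\lambda_{\tau,n+1})$ at $\tau c$. These weights are Zariski dense, so comparing roots in \eqref{eq:cap} gives
\[
\HC(\tCap_\tau)=\Capl_\tau\Capl_\tau^\dagger.
\]
On locally analytic vectors, $\ev$ kills the image of $\mf u$ and commutes with $\mf g$ up to a twist that adds $a$ to every weight. Hence
\[
\ev\circ\,\tCap_\tau(X)=\Capl_\tau(X-a)\Capl^\dagger_\tau(X+a)\circ\ev.
\]
Since $\ev$ is $R^{\rig}$-linear and surjective on these vectors, Theorem \ref{thm:unitary} completes the proof.
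\end{proof}

We write $D_\chi$ for the image of $\wt D$ under $R\to\TT$. Its Frobenius characteristic polynomials are given by \eqref{eq:satake}.

\section{Twisting and the proof of the main theorem}\label{sec:twist}

\subsection{Choosing the characters}

Let $\Omega\subset\ol k^\times$ be the finite group generated by $\ell$ and by all eigenvalues of $\ol\rho$ and $\ol\rho^\dagger$. Call a Dirichlet character $\psi$ \emph{auxiliary} if its order is prime to $2p|\Omega|$, its conductor is prime to $N_0\ell$, and $\psi(\ell)\ne1$.

\begin{lemma}\label{lem:char}
\begin{enumerate}[label=(\arabic*)]
\item Let $\psi$ be auxiliary. Then $\psi\eps^a$ is generic for all $a\in\Z$. If $\psi(g)\ne1$, then $(\ol\rho\,\ol\psi)(g)$ and $(\ol\rho^\dagger\ol\psi^{-1})(g)$ have no common eigenvalue.
\item For each finite place $v$ there is an auxiliary $\psi$, unramified at $v$, with $\psi(\Frob_v)\ne1$. Its conductor can be taken prime to any given integer.
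\end{enumerate}
\end{lemma}

\begin{proof}
If $\psi(g)\ne1$ then $\ol\psi(g)^2\notin\Omega$. So the ratio of an eigenvalue of $(\ol\rho\,\ol\psi)(g)$ to one of $(\ol\rho^\dagger\ol\psi^{-1})(g)$ is never a power of $\ell$. This proves (1), because $\ol\rho$ and $\ol\rho^\dagger$ are each generic at $\ell$ and $\eps(\Frob_\ell)=\ell^{-1}$.

Let $b>1$ be an integer, $r>b$ a prime, and $q$ a prime factor of $(b^r-1)/(b-1)$. Then $b$ has order $r$ modulo $q$. So $q>r$, and some character modulo $q$ of $r$-power order is nontrivial on $b$. For (2), multiply two such characters, for $b=\ell$ and $b=q_v$, using two distinct large primes $r$.
\end{proof}

\subsection{The Galois representation}

The statement of Theorem \ref{thm:intro} presupposes $\rho$. It is constructed modulo a nilpotent ideal in \cite{Sch15}, and that ideal is removed in \cite{CGH20,IM26} under splitting hypotheses on $p$. We extract it from the determinants $D_\psi$ by a variant of the twisting argument of \cite{HLTT16,Sch15}. A reader who takes $\rho$ as given can skip this subsection.

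\begin{proposition}\label{prop:rho}
There is a continuous $\rho:\Gal_{F,N_0}\to\GL_n(\TT)$ with $\det(X-\rho(\Frob_v))=P_v$ for all $v\nmid N_0$, and $\TT$ is a coefficient ring.
\end{proposition}

\begin{proof}
Put $\mc G=\Gal_{F,N_0}$. Fix an auxiliary $\psi$, with image $\Delta$, and let $\mc G_\psi=\Gal_{F,N}$ be the group on which $D_\psi$ is defined. The map $\mc G_\psi\to\mc G\times\Delta$ is onto, as one sees from the inertia groups at the primes dividing the conductor.

Let $g\in\mc G_\psi$ with $\psi(g)\ne1$. By Lemma \ref{lem:char}(1) and Hensel's lemma, there is a unique pair $\Phi_\psi(g)=(P_g,Q_g)$ of monic lifts of the characteristic polynomials of $\ol\rho(g)$ and $\ol\rho^\dagger(g)$ such that
\begin{equation}\label{eq:factor}
D_\psi(X-g)=P_g^{[\psi(g)]}\,Q_g^{[\psi(g)^{-1}]}.
\end{equation}
This pair is continuous in $g$, and it equals $(P_v,Q_v)$ if $g=\Frob_v$.

Let $\psi'$ be another auxiliary character, of conductor prime to that of $\psi$. The fibre product $\mc G_\psi\times_{\mc G}\mc G_{\psi'}$ is the Galois group of a compositum. By Chebotarev, $\Phi_\psi(g)=\Phi_{\psi'}(g')$ for all $(g,g')$ in this group at which both sides are defined. Both domains of definition surject onto $\mc G$, so both functions are pulled back from a single continuous function $g\mapsto(P_g,Q_g)$ on $\mc G$. Varying $\psi'$ as in Lemma \ref{lem:char}(2), we see that its value at \emph{every} $\Frob_v$ is $(P_v,Q_v)$. By Chebotarev again, \eqref{eq:factor} holds on all of $\mc G_\psi$.

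Thus the characteristic polynomials of $D_\psi$ factor through $\mc G\times\Delta$. So does $D_\psi$ itself, by Amitsur's formula \cite[Lemma 1.12]{Che14}. Let $e\in\OO[\Delta]$ be the idempotent of the inclusion $\Delta\subset\OO^\times$. It is central, so $D_\psi$ is the product of the two determinants
\[
D_1(x)=D_\psi(ex+1-e),\qquad D_2(x)=D_\psi((1-e)x+e)
\]
\cite[Lemmas 2.2, 2.4]{Che14}. Their reductions come from $\ol\rho\,\ol\psi$ and $\ol\rho^\dagger\ol\psi^{-1}$. For $\delta\in\Delta\setminus\{1\}$, uniqueness in \eqref{eq:factor} gives $D_1(X-(g,\delta))=P_g^{[\delta]}$. As $(1,\delta)e=\delta e$, this says that $D_1(X-(g,1))=P_g$. Since $\ol\rho$ is absolutely irreducible, $D_1|_{\mc G}$ comes from a representation $\rho$ \cite[Theorem 2.22]{Che14}.

Finally, $\TT$ is topologically generated by the image of the deformation ring of $\ol\rho$ and the finitely many $T_{v,j}$ with $v\mid N_0$, $v\notin S$. Hence it is Noetherian.
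\end{proof}

\subsection{Conclusion}

\begin{theorem}[Theorem \ref{thm:intro}]\label{thm:main}
Let $F$ be a CM field containing an imaginary quadratic field, $p$ any prime, and $\mf m\subset\TT^S(K^p)$ a non-Eisenstein decomposed generic maximal ideal. For every $i\ge0$, the algebra $Z(\mf g)$ acts on $\wt\HH^i(K^p,L)^{\la}_{\mf m}$ through $\zeta^C_\rho:Z(\mf g)\to\TT^{\rig}$.
\end{theorem}

\begin{proof}
Fix an auxiliary $\psi$ and let $\chi=\psi\eps^a$. By \eqref{eq:satake} and Chebotarev, $D_\chi$ comes from the representation $\rho\chi\oplus\rho^\dagger\chi^{-1}$. So Theorem \ref{thm:levi} and Lemma \ref{lem:sen} give
\[
\Capl_\tau(X-a)\,\Capl^\dagger_\tau(X+a)=\Sen_\tau(\rho)(X-a)\,\Sen_\tau(\rho^\dagger)(X+a)
\]
on $\Pi^{i,\la}$, for every integer $a$. Both sides are polynomials in $X$ and $a$ with coefficients in the $L$-vector space $\End_L(\Pi^{i,\la})$. They therefore agree as polynomials in the independent variables $X_1=X-a$ and $X_2=X+a$. The second factors are monic of degree $n$, so the coefficient of $X_2^n$ gives $\Capl_\tau(X_1)=\Sen_\tau(\rho)(X_1)$. By \eqref{eq:zeta}, this is the assertion.
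\end{proof}

\begin{remark}
In \cite{IM26} the character $\zeta^C$ is defined from a representation over $\TT^S(K^p)_{\mf m}$. That ring acts through its quotient $\TT$, and over $\TT$ the representation has the same determinant as $\rho$, by Chebotarev. By Lemma \ref{lem:sen} the two characters act by the same operators, so Theorem \ref{thm:main} contains the main theorem of \cite{IM26}. Specializing at a point $x$ of $\TT^{\rig}$ shows that the locally analytic vectors of the $x$-eigenspace have infinitesimal character $\zeta^C_{\rho_x}$, as conjectured in \cite{DPS25}.
\end{remark}

\end{document}
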